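\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{paraga}.}\ }

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\Id{\mathrm{Id}}
\def\Leb{\mathrm{Leb}}
\def\bu{\mathbf u}
\def\bv{\mathbf v}

\title{\textbf{Smooth irrational invariant curves of twist maps\\ are never isolated}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an invariant curve of class $C^r$, $r>4$, of a $C^r$ area-preserving twist map is accumulated on both sides by other invariant curves as soon as its rotation number is irrational. There is no arithmetic condition, and the dynamics on the curve need not be differentiably conjugate to a rotation. In particular, an irrational boundary of a Birkhoff instability zone of a smooth twist map is never smooth. This gives a negative answer, for $r>4$, to questions of Arnaud, of Fayad and Krikorian, and of Katok and Krikorian. In the smooth case, KAM curves fill an asymptotically full proportion of suitable neighborhoods of the curve, although their lower density on one side can be zero.
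\end{abstract}

\section{Introduction and main result}

\paraga Let $\T:=\R/\Z$ and let $J\subset\R$ be an open interval. By a \emph{twist map} we mean an area-preserving diffeomorphism $F=(F_1,F_2)$ of $\T\times J$, isotopic to the identity, such that $\partial_yF_1(x,y)>0$. An \emph{invariant curve} is an $F$-invariant graph $\Gamma$ of a continuous function $\psi:\T\to J$, and it is of class $C^r$ if $\psi$ is (non-integer values of $r$ refer to H\"older classes). The dynamics on $\Gamma$ is given by the circle map
\[ f(x):=F_1(x,\psi(x)), \]
whose rotation number we denote by $\alpha$. If $\alpha$ is irrational, its irrationality exponent $\nu(\alpha)\in[2,\infty]$ is the infimum of the numbers $\nu$ for which $\inf_{p/q}q^{\nu}|\alpha-p/q|>0$. The number $\alpha$ is Diophantine if $\nu(\alpha)<\infty$, Liouville otherwise, and of constant type if $\inf_{p/q}q^{2}|\alpha-p/q|>0$. A \emph{KAM curve} is a $C^\infty$ invariant curve for which $f$ is $C^\infty$ conjugate to a Diophantine rotation.

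The open annuli that are free of invariant curves, and maximal with this property, are the \emph{instability zones} of Birkhoff. Their boundaries generically have irrational rotation number (\cite{Her83}), and little is known about them. Arnaud asked in \cite{Arn14} whether such an irrational boundary can be smooth. Fayad and Krikorian asked for a $C^r$ twist map, $r\in[2,\infty)\cup\{\omega\}$, with a $C^r$ invariant curve that is not accumulated by other invariant curves (\cite[Question 27]{FK18}). Katok and Krikorian pointed out that isolated curves with rational rotation number exist, and suggested that their construction might lead to irrational ones (\cite{KK22}).

For smooth $F$ and $\Gamma$, two irrational cases were understood. If $\alpha$ is Diophantine, then $\Gamma$ is a KAM curve by the Herman--Yoccoz theorem (\cite{Her79}, \cite{Yoc84}), and it is accumulated by KAM curves, even without twist (\cite{FK09}). If $\alpha$ is Liouville but $f$ is smoothly conjugate to a rotation, we are in the discrete-time version of the setting of Bounemoura \cite{Bou16}. Improving on \cite{EFK15}, he showed that KAM tori have density one at any non-degenerate quasi-periodic torus. This leaves the curves on which $f$ cannot be linearized. They exist for every Liouville $\alpha$, since there are smooth $f$ with this rotation number that are not $C^1$ conjugate to a rotation (\cite{Her79}), and every $f$ is realized on $\{y=0\}$ by the twist map
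\begin{equation}\label{model}
F_f(x,y):=\big(f(x)+y/f'(x),\,y/f'(x)\big).
\end{equation}
Our main result covers all cases at once.

\begin{theorem}\label{main}
Let $\Gamma$ be an invariant curve of a twist map $F$, with irrational rotation number $\alpha$.
\begin{itemize}
\item[(i)] If $F$ and $\Gamma$ are of class $C^r$ with $r>4$, then $\Gamma$ is a limit, from above and from below, of invariant curves disjoint from it.
\item[(ii)] If $F$ is of class $C^\infty$ and $\Gamma$ is of class $C^r$ with $r>\min\{4,\nu(\alpha)\}$, then every neighborhood of $\Gamma$ contains, on each side of $\Gamma$, a union of KAM curves of positive Lebesgue measure.
\end{itemize}
In both cases $\Gamma$ is Lyapunov stable and does not bound an instability zone.
\end{theorem}

The theorem applies in particular to analytic curves of analytic maps, and to the irrational smooth invariant curves of a smooth billiard table with positive curvature. Theorems~\ref{finite}, \ref{smooth} and~\ref{boot} below say more. For smooth $F$ and $\Gamma$, the proportion of KAM curves tends to one along a basis of invariant neighborhoods of $\Gamma$. The neighborhoods do have to be chosen: by Theorem~\ref{density}, the density one conclusion of \cite{Bou16} is false for general smooth irrational curves.

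The strategy is taken from \cite{Bou16}. There, no Birkhoff normal form is used. One blows up a thin neighborhood of the torus, averages the torsion over a finite time dictated by periodic approximations of the frequency, and rescales time so that the averaged torsion has order one. A classical KAM theorem then applies, whatever the frequency. For us there is no linear motion to average along, and the derivatives of the iterates of $f$ may be unbounded. We therefore replace the single blow-up by a chain of boxes of equal area, which follow an orbit of $f$ and have very different shapes. Each box contributes a positive amount of torsion, and the area is chosen so that the contributions add up to one. Positivity makes the errors negligible, with no need to compare the shapes of the boxes.

\paraga Several other ideas are borrowed. Commuting pairs of area-preserving maps come from MacKay's renormalization \cite{Mac83}. The scheme of gluing a fundamental domain, applying Moser's theorem to the return map and lifting the curves was used near separatrices in \cite{KK22}; see also \cite{KW26} for that problem. The control of the iterates of $f$ through the Schwarzian derivative goes back to \cite{Yoc84}.

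Part (ii) also uses a regularity result, Theorem~\ref{boot}: for a smooth map, an invariant curve of class $C^r$ with $r>\nu(\alpha)$ is smooth. Katznelson and Ornstein \cite{KO93} proved that $C^{2+\varepsilon}$ curves gain regularity when the partial quotients of $\alpha$ satisfy $a_n=O(n^2)$; see the account in \cite{GLW25}. For those numbers, which have full measure, the threshold $2$ is theirs. What we add is the threshold $\nu(\alpha)$ for every Diophantine number. The computations of \cite{OP08} indicate that critical golden curves have regularity between $C^{1.7}$ and $C^2$, so there seems to be little room below $2$.

We do not know whether the number $4$ is optimal. Some regularity is needed, since any irrational invariant curve becomes the boundary of an instability zone after a $C^1$-small perturbation of the map (\cite{Arn14}). The following cases are not decided here.

\begin{question}
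For which $r\in[2,4]$ can an irrational $C^r$ invariant curve of a $C^r$ twist map bound an instability zone?
\end{question}

\begin{question}
Can a $C^2$ curve with Liouville rotation number bound an instability zone of a $C^\infty$ twist map?
\end{question}

\section{Proof}

\paraga Suppose that $\alpha$ is irrational and that $F$ and $\psi$ are of class $C^r$, where $r>4$ may be taken finite and non-integer. The change of variables $(x,y)\mapsto(x,y-\psi(x))$ preserves the area and the twist, so we assume $\Gamma=\{y=0\}$. We lift all maps to the universal cover without changing their names, and put $T(x,y):=(x+1,y)$. Near $\Gamma$,
\begin{equation}\label{form}
F(x,y)=\big(f(x)+y\,a(x,y),\ y\,b(x,y)\big),\qquad a(x,0)>0,\quad b(x,0)=1/f'(x),
\end{equation}
with $f$ of class $C^r$ and $a,b$ of class $C^{r-1}$.

Consider the infinite sequence of pairs of consecutive convergents of $\alpha$ such that
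\[ p'/q'<\alpha<p/q,\qquad q'<q,\qquad pq'-p'q=1. \]
We index these pairs by $n$ and usually omit the index. Limits are taken as $n\to\infty$, and $C$ denotes constants independent of $n$. Let $\varphi:=f^{q'}-p'$. Comparing rotation numbers, we have $\varphi^{-1}<f^q-p<\Id<\varphi$. We shall use three classical facts, valid for any $C^3$ circle diffeomorphism with irrational rotation number (\cite[Chapters V--VII]{Her79}, \cite{Yoc84}):
\begin{itemize}
\item for every $x$, the intervals $f^i([x,\varphi(x)])$, $0\le i<q$, have disjoint interiors in $\T$;
\item $\varphi-\Id\to0$ uniformly;
\item $Df^{q'}\to1$ and $Df^{q}\to1$ uniformly.
\end{itemize}
For $0\le i\le q$, set
\[ x_i:=f^i(0),\qquad \ell_i:=\varphi(0)\,Df^i(0),\qquad g_i(X):=\frac{f^i(\ell_0X)-x_i}{\ell_i}, \]
so that $g_i(0)=0$ and $g_i'(0)=1$. Fix $L\ge1$. As $D\varphi\to1$, the interval $[-L\ell_0,L\ell_0]$ is covered by a bounded number of intervals $[\varphi^j(0),\varphi^{j+1}(0)]$. Its first $q$ iterates therefore have bounded total length. Since $\log f'$ is Lipschitz, $|\log g_i'|\le C(L)$ on $[-L,L]$. In particular $\ell_i$ is comparable to the length of $f^i([0,\varphi(0)])=[x_i,\varphi(x_i)]$, whence
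\begin{equation}\label{lengths}
\sum_{i<q}\ell_i\le C,\qquad \max_{i\le q}\ell_i\to0.
\end{equation}

We can now define the scalings. Let $\sigma(x):=a(x,0)/f'(x)>0$ and
\[ A:=\Big(\sum_{i<q}\frac{\sigma(x_i)}{\ell_i^{2}}\Big)^{-1},\qquad h_i:=\frac{A}{\ell_i},\qquad w_i:=\frac{A\,\sigma(x_i)}{\ell_i^2},\qquad W_i:=\sum_{j<i}w_j. \]
Then
\begin{equation}\label{weights}
w_i>0,\qquad W_q=1,\qquad h_i\le Cw_i\ell_i\le C\ell_i\quad(0\le i<q).
\end{equation}
The charts $\Lambda_i(X,Y):=(x_i+\ell_iX,\,h_iY)$ all multiply areas by $A$. So the maps
\[ P_i:=\Lambda_i^{-1}F^i\Lambda_0,\qquad 0\le i\le q, \]
preserve the area, and they preserve the line $\{Y=0\}$.

\paraga The next proposition plays the role of the normal form of \cite{Bou16}. We write $Z_w(X,Y):=(X+wY,Y)$.

\begin{proposition}\label{average}
Let $B\subset\R^2$ be a compact rectangle. For large $n$, the maps $P_i$, $0\le i\le q$, are defined on $B$, and
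\[ \max_{i\le q}|P_i|_{C^{r-1}(B)}\le C(B),\qquad \max_{i\le q}|P_i-Z_{W_i}|_{C^0(B)}\to0. \]
\end{proposition}

\begin{proof}
All estimates are uniform in $i$ and on compact sets. We start with the dynamics on $\Gamma$. By the chain rule for the Schwarzian derivative and \eqref{lengths},
\[ \mathrm{Sch}\,g_i(X)=\sum_{j<i}(\mathrm{Sch}\,f)(f^j(\ell_0X))\,\ell_j^2\,g_j'(X)^2\longrightarrow0. \]
The positive function $u:=(g_i')^{-1/2}$ is locally bounded, and satisfies $u(0)=1$ and $u''=-\frac12(\mathrm{Sch}\,g_i)u$. Thus $u''\to0$ and $u(X)=1+u'(0)X+o(1)$ on $[-L,L]$. Positivity forces $|u'(0)|\le1/L+o(1)$, and $L$ is arbitrary. Hence $u\to1$ in $C^1$, and $g_i\to\Id$ in $C^2$.

For a diffeomorphism $g$ of $\R$, let $\hat g(x,y):=(g(x),y/g'(x))$. We have $\hat g_i=\Lambda_i^{-1}\hat f^{\,i}\Lambda_0$, and we have just seen that $\hat g_i^{\pm1}\to\Id$ in $C^1$. By \eqref{form}, the map $E:=\hat f^{-1}F$ satisfies
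\[ E(x,y)=\big(x+\sigma(x)y+O(y^2),\ y+O(y^2)\big). \]
So by \eqref{weights},
\[ E_i:=\Lambda_i^{-1}E\Lambda_i=Z_{w_i}+O(h_i+h_i^2/\ell_i)=Z_{w_i}+O(w_i\ell_i). \]
In particular $E_i$ moves points by $O(w_i)$, and the mean value theorem gives
\[ \hat g_i^{-1}E_i\,\hat g_i=Z_{w_i}+o(w_i). \]
The maps $Q_i:=\hat g_i^{-1}P_i$ satisfy $Q_0=\Id$ and $Q_{i+1}=(\hat g_i^{-1}E_i\hat g_i)\,Q_i$. Let $B'$ be a compact set containing the $1$-neighborhood of $Z_w(B)$ for all $w\in[0,1]$. The linear maps $Z_w$, $w\in[0,1]$, have norm at most $2$. Therefore, as long as $Q_j(B)\subset B'$ for $j<i$,
\[ |Q_i-Z_{W_i}|_{C^0(B)}\le2\sum_{j<i}o(w_j)=o(1). \]
For large $n$ this implies $Q_i(B)\subset B'$, so the estimate holds for all $i\le q$ by induction. This proves the second assertion, and shows that all the sets $P_i(B)$ lie in a fixed rectangle $B''$.

For the first assertion, write $P_{i+1}=G_iP_i$, where $G_i:=\Lambda_{i+1}^{-1}F\Lambda_i$ is given by
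\[ G_i(X,Y)=\Big(\int_0^X\frac{f'(x_i+\ell_it)}{f'(x_i)}\,dt+w_iY\,\frac{a(\Lambda_i(X,Y))}{a(x_i,0)},\ \ Y\,\frac{b(\Lambda_i(X,Y))}{b(x_i,0)}\Big). \]
The linear part of $\Lambda_i$ has norm $O(\ell_i)$, so $\varepsilon_i:=|G_i-\Id|_{C^{r-1}(B'')}\le C(\ell_i+w_i)$, and $\sum_{i<q}\varepsilon_i\le C$. The chain rule now bounds $P_i$ in $C^1(B)$. Recall the composition inequality $|v\circ P|_{C^{r-1}}\le C|v|_{C^{r-1}}(1+|P|_{C^{r-1}})$, whose constant depends on $P$ only through its $C^1$ norm. Applied to $v=G_i-\Id$, it gives
\[ 1+|P_{i+1}|_{C^{r-1}(B)}\le(1+C\varepsilon_i)\big(1+|P_i|_{C^{r-1}(B)}\big), \]
and the product of these factors is bounded.
\end{proof}

\paraga Let us say that a sequence of maps \emph{converges strongly} on an open set if, on each compact subset, it is eventually defined, bounded in $C^{r-1}$ and uniformly convergent. This implies local convergence in $C^s$ for all $s<r-1$. It is preserved by composition, and by inversion when the limit is a diffeomorphism.

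The group $\mathcal G\simeq\Z^2$ generated by $F$ and $T$ has the basis
\[ \bu:=T^{-p'}F^{q'},\qquad \bv:=T^{-p}F^q,\qquad\text{with}\qquad T=\bu^q\bv^{-q'},\quad F=\bu^p\bv^{-p'}. \]
Consider the commuting maps $U:=\Lambda_0^{-1}\bu\Lambda_0$ and $V:=\Lambda_0^{-1}\bv\Lambda_0$. They are obtained by following $P_{q'}$ and $P_q$, respectively, with the affine maps
\[ (X,Y)\mapsto\Big(1+Df^{q'}(0)X,\frac{Y}{Df^{q'}(0)}\Big),\qquad (X,Y)\mapsto\Big(-\beta_n+Df^{q}(0)X,\frac{Y}{Df^{q}(0)}\Big), \]
where $\beta_n:=(p-f^q(0))/\ell_0$. As $\varphi^{-1}<f^q-p<\Id$, we have $0<\beta_n\le1+o(1)$. We pass once and for all to a subsequence along which $\beta_n\to\beta\in[0,1]$ and $W_{q'}\to\kappa\in[0,1]$. By Proposition~\ref{average}, $U$ and $V$ converge strongly on $\R^2$ to
\[ U_\infty(X,Y)=(X+1+\kappa Y,\,Y),\qquad V_\infty(X,Y)=(X-\beta+Y,\,Y). \]
For $|I|<1/2$, let $Y=Y(I)$ be the branch of solutions of $Y+\kappa Y^2/2=I$ with $Y(0)=0$. The map $\Xi(\theta,I):=((1+\kappa Y)\theta,\,Y)$ preserves the area, and
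\[ \Xi^{-1}U_\infty\Xi=T,\qquad \Xi^{-1}V_\infty\Xi=R_\infty:(\theta,I)\mapsto(\theta+\omega(I),I),\qquad \omega(I):=\frac{Y-\beta}{1+\kappa Y}. \]
The function $\omega$ is analytic and $\omega'=(1+\kappa\beta)(1+\kappa Y)^{-3}>0$. For $|I|\le1/4$ we have
\begin{equation}\label{numbers}
-0.3\le Y\le0.25,\qquad 0.7\le1+\kappa Y\le1.25,\qquad -1.9\le\omega\le0.25.
\end{equation}

\begin{proposition}\label{glue}
There are area-preserving maps $\Psi=\Psi_n$, which send $\{I=0\}$ into $\{Y=0\}$ and converge strongly to $\Xi$ on $\R\times(-1/3,1/3)$, and lifts $R=R_n$ of exact area-preserving embeddings $\T\times[-1/4,1/4]\to\T\times\R$, which converge to $R_\infty$ in $C^s$ for all $s<r-1$, such that
\begin{equation}\label{conj}
U\Psi=\Psi T,\qquad V\Psi=\Psi R
\end{equation}
on any given compact subset of $\R\times[-1/4,1/4]$, for $n$ large.
\end{proposition}

\begin{proof}
Let $\tilde U:=\Xi^{-1}U\Xi$. The area-preserving map $\tilde UT^{-1}:(\theta,I)\mapsto(\theta',I')$ converges strongly to the identity. It thus has a generating function $S(\theta,I')$ on $[-1,2]\times[-2/5,2/5]$:
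\[ \theta'=\theta+\partial_{I'}S,\qquad I=I'+\partial_\theta S,\qquad S(0,0)=0. \]
This function is bounded in $C^r$ and tends to zero in $C^2$. It vanishes for $I'=0$, because the line $\{I=0\}$ is invariant. Take a smooth function $\chi(\theta)$, equal to $0$ for $\theta\le1/3$ and to $1$ for $\theta\ge2/3$. Then $\chi S$ generates an area-preserving map $\Phi^0$ on $(-1/3,4/3)\times(-1/3,1/3)$, which preserves $\{I=0\}$ and converges strongly to the identity. It equals $\Id$ for $\theta<1/3$ and $\tilde UT^{-1}$ for $\theta>2/3$, so $\Phi^0T=\tilde U\Phi^0$ for $|\theta|<1/3$. Consequently the formulas
\[ \Phi:=\tilde U^j\Phi^0T^{-j}\qquad\text{for } j-1/3<\theta<j+4/3,\quad j\in\Z, \]
agree on the overlaps. They define maps that converge strongly to the identity, and $\Psi:=\Xi\Phi$ satisfies the first relation in \eqref{conj}.

For large $n$, the map $\Phi$ is $C^1$-close to the identity, hence injective, on any given compact rectangle. So $R:=\Psi^{-1}V\Psi$ is well defined on $[-1,2]\times[-1/4,1/4]$, and converges to $R_\infty$. It commutes with $T$ because $V$ commutes with $U$. We extend it by periodicity, and the second relation in \eqref{conj} extends by applying powers of $U$. Being $C^1$-close to $R_\infty$, the map $R$ induces an embedding of the annulus. This embedding preserves the area and the circle $\{I=0\}$, so it is exact.
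\end{proof}

\paraga The chart $\Lambda_0\Psi$ only sees a tiny box. We have to check that an invariant curve of $R$ gives a whole invariant graph of $F$.

\begin{proposition}\label{lift}
The following holds for large $n$. Let $c:\T\to[-1/5,1/5]$ be of class $C^s$, $1\le s\le r-1$, with $|c'|\le1/100$ and with $R$-invariant graph. Then the arcs
\begin{equation}\label{arcs}
\{F^i\Lambda_0\Psi(t,c(t))\;|\;|t|\le10\},\qquad 0\le i<q,
\end{equation}
project onto an invariant curve $\Gamma(c)$ of $F$, of class $C^s$. It is the graph of a function of $C^1$ norm at most $C|c'|_{C^0}+o(1)$, which is positive if $c>0$ and negative if $c<0$.

If $R$ is conjugate on the graph of $c$ to the rotation by $\omega_0$, then $F$ is conjugate on $\Gamma(c)$ to the rotation by $(p-p'\omega_0)/(q-q'\omega_0)$. This conjugacy is smooth if $F$, $c$ and the first conjugacy are.
\end{proposition}

\begin{proof}
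Write $R(t,c(t))=(\rho(t),c(\rho(t)))$. By \eqref{numbers}, $-2<\rho(t)-t<1/2$ for large $n$. Let $\mathcal G$ act on $\R$ by $\bu\cdot t:=t+1$ and $\bv\cdot t:=\rho(t)$. For $t\in D:=[-10,10]$, put $\zeta(t):=\Lambda_0\Psi(t,c(t))$. We claim that
\begin{equation}\label{equiv}
\zeta(\gamma\cdot t)=\gamma(\zeta(t))
\end{equation}
whenever $\gamma\in\mathcal G$ and $t,\gamma\cdot t\in D$. For $\gamma=\bu^{\pm1}$ or $\bv^{\pm1}$, this is \eqref{conj}. For $\gamma=\bu^j\bv^k$, we go from $t$ to $\gamma\cdot t$ by such moves without leaving $D$: we apply $\bv^{\pm1}$ a total of $|k|$ times, each time after returning to $[0,1)$ by means of $\bu^{\pm1}$, and we finish with $\bu^{\pm1}$. Since $\bu$ acts freely, its total exponent is $j$, and the claim follows. Hence $\zeta$ extends to a $C^s$ map on $\R$ which satisfies \eqref{equiv} for all $t$ and $\gamma$.

For $m\in\Z$, let $\gamma_m:=\bu^m\bv^{-\lfloor mq'/q\rfloor}$ and $t_m:=\gamma_m\cdot0$. Then $\gamma_m=T^jF^i$ with $0\le i<q$, we have $\gamma_{m+q}=T\gamma_m$, and $\gamma_m^{-1}\gamma_{m+1}$ is $\bu$ or $\bu\bv^{-1}$. It follows that $t_{m+1}>t_m+1/2$, and that
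\[ [t_m,t_{m+1}]=\gamma_m\cdot[0,e_m]\qquad\text{with}\quad 1/2<e_m<3. \]
Up to an increasing change of parameter, the restriction of $\zeta$ to $[t_m,t_{m+1}]$ is thus
\begin{equation}\label{piece}
t\mapsto T^j\Lambda_iP_i\Psi(t,c(t)),\qquad 0\le t\le e_m.
\end{equation}
On $D$, the curve $P_i\Psi(t,c(t))$ is within $o(1)$ in $C^1$ of
\begin{equation}\label{approx}
\big((1+\kappa Y)t+W_iY,\ Y\big),\qquad Y=Y(c(t)).
\end{equation}
By \eqref{numbers} and the bound on $c'$, its abscissa has derivative larger than $1/2$. So the abscissa $\zeta_1$ of $\zeta$ has a positive derivative everywhere. As $\zeta(\R)$ is invariant by $T$ and $F$, it is the lift of an invariant curve $\Gamma(c)$. This curve contains the arcs \eqref{arcs} and is covered by them.

The height of the piece \eqref{piece} is $O(h_i)$ and has the sign of $c$. Its slope is at most $C(h_i/\ell_i)(|c'|_{C^0}+o(1))$. With \eqref{lengths} and \eqref{weights}, this gives the $C^1$ estimate.

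Finally, a conjugacy of $\rho$ to the rotation by $\omega_0$ turns the actions of $T$ and $F$ on $\R$ into the translations by $q-q'\omega_0$ and $p-p'\omega_0$. The last statement follows by composing with $\zeta_1$ and rescaling.
\end{proof}

Since $pq'-p'q=1$, the new rotation number is Diophantine, or of constant type, exactly when $\omega_0$ is.

\paraga We shall use two forms of the invariant curve theorem. In both, $R_\infty(\theta,I)=(\theta+\omega(I),I)$ with $\omega$ analytic and $\omega'>0$, and the $R_n$ are exact area-preserving embeddings of $\T\times[-1/4,1/4]$.
\begin{itemize}
\item[(a)] (\cite[Chapter IV]{Her83}.) Suppose that $R_n\to R_\infty$ in $C^s$ for some $s>3$, that $|I_0|<1/4$ and that $\omega(I_0)$ is of constant type. Then for large $n$, $R_n$ has an invariant graph with rotation number $\omega(I_0)$, of class $C^{s'}$ for some $s'>2$. These graphs converge to $\{I=I_0\}$ in $C^1$.
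\item[(b)] (\cite{Pos82}, with \cite{Dou82} for the passage from flows to maps.) Suppose that $R_n\to R_\infty$ in $C^\infty$. Then there are closed sets $\mathcal K_n\subset\T\times[-1/5,1/5]$, which are unions of KAM curves of $R_n$ with slopes tending uniformly to zero, such that
\[ \eta_n:=\Leb\big((\T\times[-1/5,1/5])\setminus\mathcal K_n\big)\to0. \]
\end{itemize}
Because $r-1>3$, statement (a) applies to the maps of Proposition~\ref{glue}. Numbers of constant type are dense, so $I_0$ can be chosen in $(0,1/5)$ or in $(-1/5,0)$. On the resulting graphs, $R_n$ is conjugate to a rotation by Denjoy's theorem. Proposition~\ref{lift} then yields the following precise version of Theorem~\ref{main}(i).

\begin{theorem}\label{finite}
Let $F$ and $\Gamma$ be of class $C^r$, $r>4$, with $\alpha$ irrational. Then $\Gamma$ is the $C^1$ limit of invariant curves lying strictly above it, and of invariant curves lying strictly below it. These curves are of class $C^{s'}$ for some $s'>2$, and their rotation numbers are of constant type.
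\end{theorem}

\paraga Suppose next that $F$ and $\Gamma$ are $C^\infty$. The objects constructed above do not depend on $r$, so $R_n\to R_\infty$ in $C^\infty$ and (b) applies. By Proposition~\ref{lift}, the projection $\mathcal K_n^*$ of the compact set
\[ \bigcup_{0\le i<q}F^i\Lambda_0\Psi\big(\mathcal K_n\cap\{|\theta|\le10\}\big) \]
is a union of KAM curves of $F$. For large $n$, we choose in $\mathcal K_n$ the graph of a function $c^+$ with $1/7\le c^+\le1/5$. Let $\mathcal U_n^+$ be the closed invariant annulus between $\Gamma$ and $\Gamma(c^+)$.

The pieces \eqref{piece} of $\Gamma(c^+)$ with $0\le m<q$ lie over intervals whose interiors are disjoint in $\T$. In its chart $T^j\Lambda_i$, each piece has width at least $1/4$ and height at least $1/10$. Thus
\[ \Leb(\mathcal U_n^+)\ge qA/40. \]
Now let $\mathcal D:=\{|\theta|\le10,\ 0\le I\le c^+(\theta)\}$. Since $P_i\Psi$ is $C^1$-close to $Z_{W_i}\Xi$, the set $P_i\Psi(\mathcal D)$ is a Jordan domain. By \eqref{numbers}, it is bounded by a segment of $\{Y=0\}$, a graph, and two arcs contained in $\{X\le-6\}$ and $\{X\ge6\}$. It therefore contains all the points between the segment and the graph with $|X|\le5$. By \eqref{approx}, the piece \eqref{piece} lies in $\{|X|\le5\}$ in its chart. So the projections of the sets $F^i\Lambda_0\Psi(\mathcal D)$, $0\le i<q$, cover $\mathcal U_n^+$, and
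\[ \Leb(\mathcal U_n^+\setminus\mathcal K_n^*)\le qA\,\Leb(\mathcal D\setminus\mathcal K_n)\le20\,qA\,\eta_n\le800\,\eta_n\,\Leb(\mathcal U_n^+). \]
A KAM curve that meets $\mathcal U_n^+$ is contained in it, by minimality. The same argument applies below $\Gamma$, and we arrive at the next statement.

\begin{theorem}\label{smooth}
Let $F$ and $\Gamma$ be of class $C^\infty$, with $\alpha$ irrational. There are KAM curves $\Gamma_n^+$ above $\Gamma$ and $\Gamma_n^-$ below $\Gamma$, converging to $\Gamma$ in $C^1$, with the following property. The closed annulus $\mathcal U_n^\pm$ between $\Gamma$ and $\Gamma_n^\pm$ contains a compact union $\mathcal K_n^\pm$ of KAM curves, and
\[ \lim_{n\to\infty}\frac{\Leb(\mathcal K_n^\pm)}{\Leb(\mathcal U_n^\pm)}=1. \]
\end{theorem}

\paraga We turn to curves that are less regular than the map, and return to the original coordinates. Let $F$ be $C^\infty$ and let $\psi$ be $C^r$, with $\nu(\alpha)<r<\infty$. Fix $\tau$ with $\nu(\alpha)-1<\tau<r-1$, so that $\inf_{p/q} q^\tau|q\alpha-p|>0$. By a theorem of Katznelson and Ornstein \cite{KO89}, a $C^r$ circle diffeomorphism with such a rotation number and with $r>\tau+1$ is conjugate to the rotation by a diffeomorphism of class $C^{r-\tau-\varepsilon}$, for all small $\varepsilon>0$. We can thus fix $\delta\in(0,1/2)$ such that
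\[ f(\xi(\theta))=\xi(\theta+\alpha)\quad\text{for a $C^{1+2\delta}$ diffeomorphism $\xi$},\qquad \tau(1+\delta)\le r-1-2\delta. \]
In particular, the functions $\log Df^N$, $N\ge0$, are bounded in $C^{2\delta}$. We are going to prove that
\begin{equation}\label{gain}
\psi\in C^s,\quad s\ge r\qquad\Longrightarrow\qquad\psi\in C^{s+\delta/2}.
\end{equation}

Let $\lambda$ be a large parameter. Constants are now independent of $\lambda$, and $|\cdot|_k$ is the $C^k$ norm on $\T$. By the Diophantine condition, there is an integer $N_*\le C\lambda^{\tau(1+\delta)}$ such that the points $N\alpha$, $0\le N\le N_*$, are $\lambda^{-1-\delta}$-dense in $\T$. Note that
\begin{equation}\label{time}
N_*\lambda^{1-s}\le C\lambda^{-2\delta}.
\end{equation}
We denote by $v_\lambda$ the convolution of a function $v$ with $\lambda K(\lambda\,\cdot)$, where the Fourier transform of $K$ is smooth, even, compactly supported and equal to $1$ near the origin. Put
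\[ d:=\psi-\psi_\lambda,\qquad g(x):=F_1(x,\psi_\lambda(x)). \]
Since $s>2$, the usual smoothing estimates give, for all integers $k\ge0$,
\[ |d|_0+|g-f|_0\le C\lambda^{-s},\qquad |d|_1+|g-f|_1\le C\lambda^{1-s},\qquad |\psi_\lambda|_{k+2}+|Dg|_{k+1}\le C_k\lambda^k. \]
So $g$ is a smooth circle diffeomorphism. We first show that its iterates up to time $N_*$ remain smooth at the scale $1/\lambda$.

\begin{proposition}\label{iterates}
For large $\lambda$, all $0\le N\le N_*$ and all integers $k\ge0$, we have $|g^N-f^N|_0\le C\lambda^{-1-2\delta}$ and
\begin{equation}\label{it}
|\log Dg^N-\log Df^N|_0\le C\lambda^{-2\delta},\qquad |\log Dg^N|_k\le C_k\lambda^k.
\end{equation}
\end{proposition}

\begin{proof}
The iterates of $f$ are uniformly Lipschitz, so $|g^N-f^N|_0\le CN|g-f|_0$. With \eqref{time}, this is the first estimate.

Let $M:=\lceil\lambda^\delta\rceil$ and $N_j:=\min\{N_*,M^j\}$. We prove \eqref{it} for $N\le N_j$ by induction on $j$. The case $j=0$ is clear. The number of steps is bounded independently of $\lambda$, so the constants are allowed to depend on $j$.

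Assume \eqref{it} for $N\le N_j$. For such $N$, the function $v:=(\log Df^N)_\lambda$ satisfies $|D^kv|_0\le C_k\lambda^{k-2\delta}$ for $k\ge1$, as well as
\[ |\log Dg^N-v|_0\le C\lambda^{-2\delta},\qquad |\log Dg^N-v|_{2k}\le C_k\lambda^{2k}. \]
Interpolating between these two bounds, we get the improved estimate
\begin{equation}\label{improved}
|D^k\log Dg^N|_0\le C_k\lambda^{k-\delta},\qquad k\ge1,\quad N\le N_j.
\end{equation}
Any $N\le N_{j+1}$ is a sum $n_1+\dots+n_M$ with $0\le n_i\le N_j$, and
\begin{equation}\label{blocks}
\log Dg^N=\sum_{i=1}^M(\log Dg^{n_i})\circ g^{n_1+\dots+n_{i-1}}.
\end{equation}
Let $N\le N_{j+1}$, and suppose that $|\log Dg^m-\log Df^m|_0\le1$ for all $m<N$. Then these $Dg^m$ are uniformly bounded, and \eqref{improved} and \eqref{blocks} give $|D\log Dg^m|_0\le CM\lambda^{1-\delta}\le C\lambda$ for $m<N$. Hence each term of the telescopic sum
\[ \log Dg^N-\log Df^N=\sum_{m<N}\big[\log D(g^m\circ g)-\log D(g^m\circ f)\big]\circ f^{N-1-m} \]
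is at most $C\lambda|g-f|_0+C|g-f|_1\le C\lambda^{1-s}$ in absolute value. By \eqref{time}, the sum is bounded by $C\lambda^{-2\delta}$, with $C$ independent of $N$. This is less than $1$ for large $\lambda$. By induction on $N$, the first inequality in \eqref{it} holds for all $N\le N_{j+1}$.

This also gives the second inequality for $k=0$. If it is known up to order $k-1$ for all $N\le N_{j+1}$, then $|D^lg^N|_0\le C_k\lambda^{l-1}$ for $1\le l\le k$. Fa\`a di Bruno's formula in \eqref{blocks}, together with \eqref{improved}, yields $|D^k\log Dg^N|_0\le C_kM\lambda^{k-\delta}\le C_k\lambda^k$.
\end{proof}

\paraga We now use the preservation of area. The image by $F$ of the graph of $\psi_\lambda$ is the graph of a function $\tilde\psi$, which is bounded in $C^2$. The function $H:=F_2-\tilde\psi\circ F_1$ is bounded in $C^2$ near $\Gamma$, and vanishes on the graph of $\psi_\lambda$. On this graph,
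\[ g'\,\partial_yH=(\partial_xF_1+\psi_\lambda'\partial_yF_1)\,\partial_yF_2-(\partial_xF_2+\psi_\lambda'\partial_yF_2)\,\partial_yF_1=\det DF=1. \]
Let $\tilde d:=\psi-\tilde\psi$. The invariance of $\Gamma$ gives
\[ \tilde d(f(x))=H(x,\psi(x))-H(x,\psi_\lambda(x))=d(x)/g'(x)+O(\lambda^{-2s}). \]
Differentiating the first equality shows that $|\tilde d|_1\le C\lambda^{1-s}$, so that $\tilde d\circ g=\tilde d\circ f+O(\lambda^{1-2s})$. With the notation $g^*v:=(v\circ g)\,g'$, we obtain $g^*\tilde d=d+O(\lambda^{1-2s})$. Equivalently,
\[ g^*d-d=e+O(\lambda^{1-2s}),\qquad e:=g^*(\tilde\psi-\psi_\lambda)=\big(F_2(\cdot,\psi_\lambda)-\psi_\lambda\circ g\big)\,g', \]
and $|e|_k\le C_k\lambda^k$ for all $k$. We apply $(g^j)^*$ and sum over $0\le j<N$, where $N\le N_*$. By Proposition~\ref{iterates} and \eqref{time}, the function $e_N:=\sum_{j<N}(g^j)^*e$ satisfies
\begin{equation}\label{transport}
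(g^N)^*d-d=e_N+O(\lambda^{-s-2\delta}),\qquad |e_N|_k\le C_kN_*\lambda^k.
\end{equation}

Fix $\varepsilon>0$ such that $(s+\delta)/(1+\varepsilon)>s+\delta/2$, and then an integer $k>s+\delta$ with $\varepsilon k\ge\tau(1+\delta)+s+\delta$. Put $t:=\lambda^{-1-\varepsilon}$, and let $x_0\in\R$. By the choice of $N_*$, there are integers $0\le N\le N_*$ and $N'$ with
\[ |N\alpha-N'-(\xi^{-1}(x_0+t)-\xi^{-1}(x_0))|\le\lambda^{-1-\delta}. \]
Then $f^N(x_0)-N'=x_0+t+O(\lambda^{-1-\delta})$. Also $|N\alpha-N'|\le C/\lambda$, so that
\[ Df^N(\xi(\theta))=\xi'(\theta+N\alpha)/\xi'(\theta)=1+O(\lambda^{-2\delta}). \]
By Proposition~\ref{iterates}, for $x\in[x_0,x_0+kt]$ we have
\[ g^N(x)-N'=x+t+O(\lambda^{-1-\delta}),\qquad Dg^N(x)=1+O(\lambda^{-2\delta}), \]
and therefore $(g^N)^*d(x)=d(x+t)+O(\lambda^{-s-\delta})$. Writing $\Delta_tv:=v(\cdot+t)-v$, equation \eqref{transport} becomes $\Delta_td=e_N+O(\lambda^{-s-\delta})$ on this interval. Taking $k$ more differences,
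\begin{align*}
|\Delta_t^{k+1}\psi(x_0)|&\le|\Delta_t^{k+1}\psi_\lambda(x_0)|+|\Delta_t^ke_N(x_0)|+C\lambda^{-s-\delta}\\
&\le CN_*(t\lambda)^k+C\lambda^{-s-\delta}\le C\,t^{(s+\delta)/(1+\varepsilon)}.
\end{align*}
This holds uniformly in $x_0$ and for all small $t>0$. The characterization of H\"older spaces by finite differences gives \eqref{gain}. Since $\delta$ does not depend on $s$, the function $\psi$ is $C^\infty$. By the Herman--Yoccoz theorem, so is $\xi$. The conclusion is as follows.

\begin{theorem}\label{boot}
Let $F$ be of class $C^\infty$, and let $\Gamma$ be an invariant curve of class $C^r$ with Diophantine rotation number $\alpha$. If $r>\nu(\alpha)$, then $\Gamma$ is a KAM curve.
\end{theorem}

We can now finish the proof of Theorem~\ref{main}. Let $F$ be $C^\infty$. If $r>\nu(\alpha)$, then $\Gamma$ is smooth by Theorem~\ref{boot}, and Theorem~\ref{smooth} applies to it. If $r>4$, Theorem~\ref{finite} provides, on each side of $\Gamma$ and arbitrarily close to it, invariant curves of class $C^{s'}$, $s'>2$, whose rotation numbers have irrationality exponent $2$. These curves are smooth by Theorem~\ref{boot}, and Theorem~\ref{smooth} applies to each of them. This proves (ii). In both (i) and (ii), the annuli between curves above and below $\Gamma$ form a basis of invariant neighborhoods of $\Gamma$, and every one-sided neighborhood contains an invariant curve. This is the last assertion of the theorem.

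\paraga It remains to show that the annuli of Theorem~\ref{smooth} cannot be replaced by arbitrary thin strips. We use a Baire argument in the style of \cite{Her79}. Consider the maps $F_f$ of \eqref{model} on $\T\times\R$, where $f$ is the lift of a smooth circle diffeomorphism, and let $\Gamma=\{y=0\}$. Let $K^-(f)$ be the union of the invariant curves of $F_f$ contained in $\{y\le0\}$, and
\[ m(f,\varepsilon):=\Leb\big(K^-(f)\cap\{-\varepsilon\le y\le0\}\big),\qquad0<\varepsilon<1. \]
If the graph of $\psi$ is invariant, then $F_f$ and $F_f^{-1}$ preserve the order on it, which means that $f+\psi/f'$ and $\Id-\psi$ are increasing. So the invariant curves that meet $\{|y|\le1\}$ are uniformly bounded and uniformly Lipschitz, locally uniformly in $f$. By Ascoli's theorem, the compact set $K^-(f)\cap\{|y|\le1\}$ depends upper semicontinuously on $f$, and so does $m(f,\varepsilon)$. Therefore the sets
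\[ \mathcal O_j:=\{f\;|\;m(f,\varepsilon)<\varepsilon/j\ \text{ for some }\varepsilon<1/j\},\qquad j\ge1, \]
are open in the $C^\infty$ topology.

Call $f$ \emph{semistable} if $f^q-p\ge\Id$ for some $p/q$, with equality on exactly one periodic orbit. We claim that such an $f$ belongs to every $\mathcal O_j$. By dominated convergence, it is enough to show that if $x_0$ is not periodic, some neighborhood of $(x_0,0)$ is disjoint from $K^-(f)\setminus\Gamma$.

Let $G:=T^{-p}F_f^q$. Choose $\eta>0$ and an open neighborhood $\mathcal N\subset\{|x-x_0|<\eta\}$ of $(x_0,0)$ such that $G(\mathcal N)\subset\{x>x_0+\eta\}$. Suppose that an invariant graph $\psi\le0$, with circle map $g$, meets $\mathcal N\setminus\Gamma$. It then lies in $\mathcal N\setminus\Gamma$ over some open interval. Let $B$ be the part of the invariant region $\{\psi(x)<y<0\}$ over this interval. In that region, the twist gives $g(x)\le F_1(x,y)\le f(x)$. So for $(x,y)\in B$ and $l\ge1$, the abscissa of $G^l(x,y)$ lies between $(g^q-p)^l(x)$ and $(f^q-p)^l(x)$. The first sequence is increasing and larger than $x_0+\eta$. The second is bounded, because $f^q-p$ has fixed points. Hence the sets $G^l(B)$, $l\ge0$, are pairwise disjoint and stay in a bounded region. As they all have the same positive area, this is a contradiction, and the claim is proved.

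Let $\mathcal X$ be the $C^\infty$ closure of the set of $f$ with irrational rotation number. It is a Baire space, in which these $f$ form a dense $G_\delta$. A semistable $f$ belongs to $\mathcal X$, since the rotation number of $f+t$ is continuous in $t$ and exceeds $p/q$ for $t>0$.

Semistable maps are also dense in $\mathcal X$. Indeed, if $f$ has irrational rotation number, the rotation number of $f+t$ is strictly increasing at $t=0$. So there are arbitrarily small $t>0$ that are maximal among the parameters giving some rational rotation number $p/q$. For such $t$, we have $(f+t)^q-p\ge\Id$, with equality on some periodic orbit. Adding a small non-negative function that vanishes exactly on this orbit makes $f+t$ semistable.

Thus each $\mathcal O_j\cap\mathcal X$ is open and dense in $\mathcal X$, and some $f\in\bigcap_j\mathcal O_j$ has irrational rotation number. For this $f$ the curve $\Gamma$ is minimal, so no other invariant curve meets it, and every invariant curve meeting $\{y<0\}$ is contained in $K^-(f)$. This establishes our last result.

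\begin{theorem}\label{density}
There is a $C^\infty$ twist map for which $\{y=0\}$ is an invariant curve with irrational rotation number, and such that the union $K$ of all its invariant curves satisfies
\[ \liminf_{\varepsilon\to0}\ \frac1\varepsilon\,\Leb\big(K\cap\{-\varepsilon\le y\le0\}\big)=0. \]
\end{theorem}

\end{document}
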